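\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\be}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\tp}{\tilde p_\nu}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Det}{Det}

\begin{document}
\title{Hardy inequalities for invariant systems of differential operators in tube domains over symmetric cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
B\'ekoll\'e, Bonami, Garrig\'os, Ricci and Sehba related the Bergman projection of a tube over a symmetric cone of rank $r$ to a Hardy inequality for the wave operator. We study this inequality for an arbitrary invariant system of constant coefficient operators. If the symbols vanish on the closed cone exactly in rank at most $\ell$, then $p$ must be smaller than $(r-1)/\ell$ times the critical exponent of the wave operator. We prove that this condition is sufficient when $\ell$ divides $r-1$, and for every $\ell$ when the weight is above an explicit bound. In the remaining cases we determine the critical exponent up to an error smaller than $1$. We also decide, for all parameters, when the system is injective on the Bergman space. This answers two endpoint questions of the above authors.
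\end{abstract}

\section{Introduction}

Let $\Omega$ be an irreducible symmetric cone of rank $r\ge2$ in $V=\R^n$, and let $T_\Omega=V+i\Omega$. As in \cite{FK}, we regard $V$ as a Jordan algebra, with unit $\be$, determinant $\Delta$ and scalar product $(x|y)=\tr(xy)$. Its Peirce constant $a$ is given by $\frac nr-1=\frac a2(r-1)$. We write $G$ for the identity component of the linear automorphism group of $\Omega$, and $K$ for the stabilizer of $\be$. Throughout, $1\le p<\infty$ and $\nu>\frac nr-1$. The Bergman space $A^p_\nu$ consists of the holomorphic functions in $L^p_\nu=L^p(T_\Omega,\Delta(y)^{\nu-n/r}dx\,dy)$, and $P_\nu$ is the orthogonal projection of $L^2_\nu$ onto $A^2_\nu$.

Put $D=\frac1i\frac{\partial}{\partial z}$ and $\Box=\Delta(D)$. The main theorem of \cite{BBGRS} states that, for $p\ge2$, the projection $P_\nu$ is bounded on $L^p_\nu$ exactly when
\begin{equation}\label{box}
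\|F\|_{L^p_\nu}\le C\,\|\Delta(\Im\,\cdot)\,\Box F\|_{L^p_\nu},\qquad F\in A^p_\nu .
\end{equation}
For $\nu\ge1$, Conjecture 1 of that paper amounts to saying that \eqref{box} holds if and only if
\[
p<\tp:=\frac{\nu+\frac{2n}r-1}{\frac nr-1}.
\]
The inequality is known in every rank for $p<2+\nu/(\frac nr-1)$; see \cite{BBPR,BBGR}. Its connection with decoupling was found in \cite{BBGR}, and the theorem of Bourgain and Demeter \cite{BD} then settled the case of rank two \cite{BN,BGN}. Calzi and Peloso \cite{CP1,CP2} extended the equivalences of \cite{BBGRS} to mixed norms and homogeneous Siegel domains.

The symbol of $\Box$ vanishes on the whole of $\partial\Omega$. In higher rank there are invariant systems which degenerate only on a smaller part of the boundary, such as the system of all minors of $D$ of a given order. Our purpose is to find the range of the Hardy inequality for these systems.

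By an \emph{invariant system} we mean a finite dimensional space $\cP\neq\{0\}$ of polynomials on $V$ which vanish at $0$, stable under composition with $G$. Choose a basis $\mathcal B$ of $\cP$, orthonormal for a $K$-invariant product, and set
\[
|\nabla_{\cP}F|(x+ig\be)=\Bigl(\sum_{P\in\mathcal B}\bigl|P(g^*D)F(x+ig\be)\bigr|^2\Bigr)^{1/2},\qquad x\in V,\ g\in G .
\]
The right hand side depends on $g$ only through $g\be$. The \emph{Hardy inequality for $\cP$} is
\begin{equation}\label{hardy}
\|F\|_{L^p_\nu}\le C\,\bigl\|\,|\nabla_\cP F|\,\bigr\|_{L^p_\nu},\qquad F\in A^p_\nu .
\end{equation}
The common zeros of $\cP$ in $\Ob$ form a closed $G$-invariant set. This set is therefore
\[
Z_\ell=\{\xi\in\Ob:\ \rank\xi\le\ell\}
\]
for some $0\le\ell\le r-1$, which we call the \emph{characteristic rank} of $\cP$. The minors of order $\ell+1$, that is, the $G$-translates of the principal minor $\Delta_{\ell+1}$, span a system of characteristic rank $\ell$. For $\cP=\mathbb C\Delta$, inequality \eqref{hardy} is \eqref{box}. We define
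\[
p_{\nu,\ell}=\frac{r-1}{\ell}\,\tp=\frac{2\nu+2+2a(r-1)}{a\ell},\qquad p_{\nu,0}=\infty .
\]

\begin{theorem}\label{main}
Let $\cP$ be an invariant system of characteristic rank $\ell$, and assume $\nu\geq1$.
\begin{enumerate}
\item If \eqref{hardy} holds, then $p<p_{\nu,\ell}$.
\item If $\ell=0$, then \eqref{hardy} holds for all $p$. If $\ell\ge1$, it holds for
\[
p<p_{\nu,\ell}-\Bigl(\frac{r-1}\ell-\Bigl\lfloor\frac{r-1}\ell\Bigr\rfloor\Bigr).
\]
In particular, if $\ell$ divides $r-1$, then \eqref{hardy} holds if and only if $p<p_{\nu,\ell}$.
\item Suppose that $\ell\ge1$ does not divide $r-1$, and let $k$ be the least positive integer such that $2\ell$ divides $r-1+k$. If
\begin{equation}\label{large}
\nu\ge\frac nr+\frac32(ak-1),
\end{equation}
then \eqref{hardy} holds if and only if $p<p_{\nu,\ell}$.
\end{enumerate}
\end{theorem}

The assumption $\nu\ge1$ is automatic except for the light cone of $\R^3$. The theorem gives the exact range for every invariant system when $r\le3$, and for the minors of order two in every rank. We shall see that $k\le r-3$, so it also gives the exact range for every system on every cone as soon as $\nu\ge4(\frac nr-1)$. For instance, consider the unweighted Bergman spaces of the Siegel half space of degree three. The Hardy inequality for the minors of order $1$, $2$ and $3$ holds exactly when $p<\infty$, $p<10$ and $p<5$ respectively. We have not been able to remove \eqref{large}; see Section 5.

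The case $\ell=r-1$, combined with the theorem of \cite{BBGRS} and duality, yields the conjectured range $\tp'<p<\tp$ for $P_\nu$ when $\nu\ge1$. It is the simplest case of our argument, and most of our attention goes to the ranks $0<\ell<r-1$.

Our second result concerns injectivity, and has no restriction on the parameters.

\begin{theorem}\label{inj}
Let $\cP$ be an invariant system of characteristic rank $\ell$. The equations $P(D)F=0$, $P\in\cP$, have a non-zero solution in $A^p_\nu$ if and only if $p>p_{\nu,\ell}$.
\end{theorem}

In particular $\Box$ is injective on $A^p_\nu$ at the endpoint $p=\tp$. This answers Question (III) of \cite[\S5]{BBGRS}, and with it the equivalent Question (IV): the natural map $A^{q'}_\nu\to(A^q_\nu)^*$ is injective for $q=\tp'$.

Let us describe the method. If \eqref{hardy} fails, some sequence of functions concentrates its spectrum on $Z_\ell$. We test such a sequence by decoupling along one row of the triangular group, using \cite{BD} and the iteration of Pramanik and Seeger \cite{PS}. For $0<\ell<r-1$ this test is not sharp, because it uses only $a\ell$ of the $a(r-1)$ directions of the last row. We recover the other directions by a non-linear step. The power $F^J$ lies in $A^{p/J}_\nu$ and concentrates on $Z_{J\ell}$. (That ranks add under multiplication is familiar from the theory of the Wallach set \cite{VR,FK}.) When no power reaches the rank $r-1$ exactly, we multiply two copies of a function, placed on overlapping blocks of a larger cone.

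Section 2 contains the preliminaries. Theorem \ref{inj} and the first two parts of Theorem \ref{main} are proved in Section 3, and the third part in Section 4. Section 5 records what is left open.

\section{The triangular group and decoupling}

\subsection{Facts about cones}

We use \cite[Chapters IV and VI]{FK}. On $\Ob$ the rank is subadditive, and it does not increase under the orthogonal projection onto a Peirce subalgebra $V(c,1)$.

Fix a Jordan frame $c_1,\dots,c_r$. Put $\be_j=c_1+\dots+c_j$, and let $\pi_j$ be the projection onto $V(\be_j,1)$, with $\pi_0=0$. Let $W_j=V(\be_{j-1},\frac12)\cap V(c_j,\frac12)$. For $v\in W_j$, let $\tau_j(v)=\exp(2v\,\square\,\be_{j-1})$ be the Frobenius transformation. Let $\delta_j(\lambda)\in G$ multiply $V(c_j,1)$, $V(c_j,\frac12)$, $V(c_j,0)$ by $\lambda^2$, $\lambda$, $1$. These maps generate the triangular group $H$. For a cone of matrices, $H$ consists of the maps $\xi\mapsto t\xi t^*$ with $t$ lower triangular with positive diagonal. We shall use the elements
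\[
h_{j,v,\sigma}=\delta_j(1/\sigma)\,\tau_j(-v),\qquad \Det h_{j,v,\sigma}=\sigma^{-2n/r},
\]
for which $t$ differs from the identity only in row $j$.

The map $g\mapsto g^*\be$ is a diffeomorphism of $H$ onto $\Omega$. Let $\mu$ be the measure on $H$ corresponding to $\Delta(y)^{\nu-n/r}dy$. For $h=h_{j,v,\sigma}$ we have
\begin{equation}\label{haar}
\int_Hu(hg)\,d\mu(g)=\sigma^{\gamma_j}\int_Hu\,d\mu,\qquad \gamma_j:=2\nu+a(2j-r-1).
\end{equation}
Indeed, $\Delta(y)^{-n/r}dy$ corresponds to a right Haar measure. Left translation by $h$ multiplies the right Haar measure of a set by $\Det\operatorname{Ad}h=\sigma^{-a(j-1)+a(r-j)}$, and it multiplies $\Delta(g^*\be)$ by $\sigma^{-2}$. Note that $\gamma_1>0$ and $\gamma_r>2a(r-1)$.

Now fix $j$, and an idempotent $c\in V(\be_{j-1},1)$ of rank $b\geq0$. Put
\[
U=V(c,1),\qquad W=V(c,\tfrac12)\cap V(c_j,\tfrac12)\subset W_j,\qquad d=\dim W=ab .
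\]
For $\xi\in V$, let $\zeta$ and $\eta$ be its projections on $U$ and $W$, and let $t=(\xi|c_j)$. The operator $A(\zeta)v=2\zeta v$ on $W$ is symmetric, and it is positive definite when $\zeta$ belongs to the open cone $\Omega_U$ of $U$. By \cite[Lemma VI.3.1]{FK}, for $v\in W$ the map $\tau_j(-v)$ preserves $\tr\xi-t$ and acts by
\[
(\zeta,\eta,t)\longmapsto\bigl(\zeta,\ \eta-A(\zeta)v,\ t-(\eta|v)+\tfrac12(A(\zeta)v|v)\bigr).
\]
When $\zeta\in\Omega_U$ we set $w=A(\zeta)^{-1}\eta$ and $S=t-\frac12(\eta|w)$. Then, for $v\in W$,
\begin{gather}
h_{j,v,\sigma}:\ (\zeta,w,S)\longmapsto\bigl(\zeta,\ (w-v)/\sigma,\ S/\sigma^2\bigr),\label{act}\\
\tr(h_{j,v,\sigma}\xi)=\tr\xi-t+\sigma^{-2}\Bigl(S+\tfrac12\bigl(A(\zeta)(w-v)\,\big|\,w-v\bigr)\Bigr).\label{trace}
\end{gather}
Moreover,
\begin{equation}\label{schur}
\xi\in\Ob,\quad\zeta\in\Omega_U,\quad\rank\pi_j\xi\le b\quad\Longrightarrow\quad S=0 .
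\end{equation}
In fact $\zeta+\eta+tc_j$ is the projection of $\pi_j\xi$ on $V(c+c_j,1)$, so its rank is at most $b$, and $\tau_j(-w)$ maps it to $\zeta+Sc_j$.

\subsection{Spectral cut-offs}

The \emph{spectrum} of a function on $V$ is the support of its Fourier transform. If $m$ is the Fourier transform of a finite measure $\check m$, we write $\|m\|_\cM$ for the total variation of $\check m$. This norm is submultiplicative, and is unchanged when $m$ is composed with a linear surjection.

Let $F$ be holomorphic in $T_\Omega$ and bounded on each set $V+i(y+\Omega)$, $y\in\Omega$. Every function in $A^p_\nu$ has this property. Write $F_y(x)=F(x+iy)$. The distribution $e^{(y|\cdot)}\widehat{F_y}$ does not depend on $y$. Its support, which we call the spectrum of $F$, is contained in $\Ob$. For $\chi\in C_c^\infty(V)$, the function
\[
F[\chi]=\bigl(\chi e^{(y|\cdot)}\bigr)(D)F_y
\]
is independent of $y\in\Omega$, and depends only on the values of $\chi$ near the spectrum of $F$. Taking $y=h^*\be$ with $h\in H$, we get
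\begin{equation}\label{cut}
F[\chi\circ h]=\bigl((\chi e^{\tr})\circ h\bigr)(D)\,F_{h^*\be}.
\end{equation}
Hence, by Young's inequality,
\begin{equation}\label{young}
\|F[\chi\circ h]\|_p\le C_\chi\|F_{h^*\be}\|_p,\qquad
\|F[\chi\circ h]\|_\infty\le C_\chi(\Det h)^{-1/p}\|F_{h^*\be}\|_p .
\end{equation}

Let $\theta\in C_c^\infty(V)$ be equal to $1$ near $0$, and put $\theta_\lambda(\xi)=\theta(\xi/\lambda)e^{-\tr\xi}$. Then
\begin{equation}\label{tail}
F_\be-F[\theta_\lambda]=m_\lambda(D)F_{\be/2},\qquad m_\lambda\to0\ \text{ in }\mathcal S(V)\ \text{ as }\lambda\to\infty .
\end{equation}
Here $m_\lambda$ is the product of $(1-\theta(\cdot/\lambda))e^{-\tr/2}$ with a fixed smooth function which has bounded derivatives, equals $1$ near $\Ob$, and vanishes at distance more than $1$ from $\Ob$.

For $F\in A^p_\nu$ and $g\in H$, put $F^g(z)=(\Det g)^{1/p}F(g^*z)$. The spectrum of $F^g$ is the image under $g$ of that of $F$. Also $\|(F^g)_y\|_p=\|F_{g^*y}\|_p$, so that
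\begin{equation}\label{norm}
\int_H\|(F^g)_{\lambda\be}\|_p^p\,d\mu(g)=\lambda^{-r\nu}\|F\|_{L^p_\nu}^p .
\end{equation}
We define
\[
N_F(\chi)=\Bigl(\int_H\|F^g[\chi]\|_p^p\,d\mu(g)\Bigr)^{1/p}.
\]
From \eqref{young} and \eqref{haar} we obtain
\begin{equation}\label{decay}
N_F(\chi\circ h_{j,v,\sigma})^p\le C_\chi\,\sigma^{\gamma_j}\|F\|^p_{L^p_\nu}.
\end{equation}

\subsection{Decoupling along a row}

Let $\xi_0\in\Ob$ and $1\le j\le r$. We use the notation of \S2.1, taking for $c$ the support idempotent of $\pi_{j-1}\xi_0$. Thus $b=\rank\pi_{j-1}\xi_0$ and $\zeta(\xi_0)\in\Omega_U$. Let $O$ be an open neighbourhood of $\xi_0$, relatively compact in $\{\zeta\in\Omega_U\}$. Identify $W$ with $\R^d$, and for a large constant $C_0$ put
\[
\Lambda_\sigma=\{v\in\sigma\Z^d:|v|\le C_0\},\qquad
\Pi_{v,\sigma}=\{\xi\in O:\ |w-v|<C_0\sigma,\ |S|<C_0\sigma^2\}.
\]
When $b=0$ we have $\Lambda_\sigma=\{0\}$ and $S=t$.

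\begin{lemma}\label{part}
Let $\chi\in C_c^\infty(O)$. There are a constant $C$ and a function $\tilde\chi\in C_c^\infty(V)$ such that, for each $0<\sigma<1$, one can find $\chi_v\in C_c^\infty(\Pi_{v,\sigma})$, $v\in\Lambda_\sigma$, with the following properties:
\begin{itemize}
\item[(a)] $\sum_v\chi_v=\chi$ near $\{\xi\in\Ob:\rank\pi_j\xi\le b\}$;
\item[(b)] $\|\chi_v\|_\cM\le C$, and $\chi_v=\chi_v\cdot(\tilde\chi\circ h_{j,v,\sigma})$ near $\Ob$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\varphi\in C_c^\infty(\Omega_U)$ equal to $1$ on $\zeta(O)$. Take $\psi\in C_c^\infty(\R^d)$ whose integer translates sum to $1$, and $\beta\in C_c^\infty(\R)$ equal to $1$ near $0$. The function $\psi_0=\varphi(\zeta)\psi(w)\beta(S)$ is smooth and compactly supported in the variables $(\zeta,\eta,t)$, so $\|\psi_0\|_\cM<\infty$. Put $\chi_v=\chi\cdot(\psi_0\circ h_{j,v,\sigma})$.

By \eqref{act}, these functions have the required supports and their sum is $\chi\,\beta(S/\sigma^2)$. So (a) follows from \eqref{schur}. The bound in (b) is clear. Finally, \eqref{trace} shows that $\tr(h_{j,v,\sigma}\xi)\le C'$ on $\supp\chi_v$. We choose $\tilde\chi$ equal to $1$ near the compact set $\Ob\cap\{\tr\le C'\}$.
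\end{proof}

Set
\[
\alpha(d,p)=\max\bigl\{d,\ dp/2,\ d(p-1)-2\bigr\}.
\]
We use the decoupling theorem in the following form. Let $B$ belong to a compact set of positive definite $d\times d$ matrices, and let $0<\rho<1$. For $v\in\rho\Z^d\cap[0,1)^d$, let $u_v\in L^p(\R^{d+1})$ have spectrum in
\[
\{(Bw,t):\ |w-v|\le C\rho,\ |t-\tfrac12(Bw|w)|\le C\rho^2\}.
\]
Then, for every $\varepsilon>0$,
\begin{equation}\label{BD}
\Bigl\|\sum_vu_v\Bigr\|_p^p\le C_\varepsilon\,\rho^{\,d-\alpha(d,p)-\varepsilon}\sum_v\|u_v\|_p^p .
\end{equation}
For $p\ge2$ this follows by H\"older's inequality from \cite[Theorem 1.1]{BD}, which bounds the $\ell^2$ decoupling constant by $C_\varepsilon\rho^{-\varepsilon}\max\{1,\rho^{-d/2+(d+2)/p}\}$. For $p\le2$ it follows by interpolation between the triangle inequality and Plancherel's theorem.

In our situation the matrix $B=A(\zeta)$ varies. The argument of \cite{PS}, also used in \cite[\S8]{BD}, deals with this.

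\begin{lemma}\label{dec}
Given $\varepsilon>0$, there are a constant $C$ and arbitrarily small values of $\sigma$ for which
\[
\Bigl\|\sum_{v\in\Lambda_\sigma}u_v\Bigr\|_p^p\le C\sigma^{\,d-\alpha(d,p)-\varepsilon}\sum_{v\in\Lambda_\sigma}\|u_v\|_p^p
\]
whenever each $u_v\in L^p(V)$ has spectrum in $\Pi_{v,\sigma}$.
\end{lemma}

\begin{proof}
We may assume $d\geq1$. Fix an integer $M\ge4np/\varepsilon$, and let $\sigma=\rho^M$, where $1/\rho$ is a large integer. Use a smooth partition of unity in $\zeta$ at scale $\rho^2$. It has $O(\rho^{-2n})$ terms, with bounded $\cM$-norms. At the cost of a factor $C\rho^{-2np}\le C\sigma^{-\varepsilon/2}$, we may thus assume that $|\zeta-\zeta_0|\le\rho^2$ on all the spectra, for some $\zeta_0\in\zeta(O)$.

For a half-open cube $Q$ of the grid $\rho^s\Z^d$, $0\le s\le M$, put $u_Q=\sum_{v\in Q}u_v$. Suppose that $s<M$. Let $v_Q$ be the corner of $Q$, and let $Q'\subset Q$ be a cube of the next grid. By \eqref{act}, the linear map $h_{j,v_Q,\rho^s}$ sends the spectrum of $u_{Q'}$ into the set where
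\[
|\zeta-\zeta_0|\le\rho^2,\qquad|w-\rho^{-s}(v_{Q'}-v_Q)|\le C\rho,\qquad|S|\le C\rho^2 .
\]
On this set $\eta=A(\zeta_0)w+O(\rho^2)$ and $t=\frac12(A(\zeta_0)w|w)+O(\rho^2)$. We apply \eqref{BD} in the variables dual to $(\eta,t)$, and integrate in the other variables. This gives
\[
\|u_Q\|_p^p\le C\rho^{\,d-\alpha(d,p)-\varepsilon/2}\sum_{Q'\subset Q}\|u_{Q'}\|_p^p .
\]
Boundedly many cubes occur for $s=0$, and each cube with $s=M$ contains at most one $v$. The lemma follows after $M$ steps.
\end{proof}

\section{Proofs of Theorem \ref{inj} and of parts 1 and 2 of Theorem \ref{main}}

\subsection{Null solutions and the necessary condition}

Let $f_\lambda(z)=\Delta((z+i\be)/i)^{-\lambda}$. This function belongs to $A^p_\nu$ if and only if $\lambda p>\nu+\frac{2n}r-1$; see \cite[\S2.2]{BBGRS}. For $\lambda_0=a\ell/2$, this condition reads $p>p_{\nu,\ell}$. Moreover $f_{\lambda_0}$ is the Fourier--Laplace transform of a measure carried by $Z_\ell$ \cite[Proposition VII.2.3]{FK}. Hence $P(D)f_{\lambda_0}=0$ for all $P\in\cP$.

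\begin{proof}[Proof of Theorem \ref{main}, part 1]
Suppose that $p\ge p_{\nu,\ell}$. Then $f_\lambda\in A^p_\nu$ for all $\lambda>\lambda_0$. For $x\in V$ and $g\in G$, consider the holomorphic function $L(z)=\log\Delta((x+gz+i\be)/i)$ on $T_\Omega$. Its imaginary part is bounded by $r\pi/2$. So each of its derivatives of positive order at $i\be$ is bounded independently of $x$ and $g$. For $P\in\mathcal B$ we have
\[
P(g^*D)f_\lambda(x+ig\be)=P(D)\bigl[e^{-\lambda L}\bigr](i\be)=q(\lambda)\,f_\lambda(x+ig\be),
\]
where $q$ is a polynomial whose degree and coefficients are bounded uniformly in $x$ and $g$. Since $q(\lambda_0)=0$, we get $|\nabla_\cP f_\lambda|\le C(\lambda-\lambda_0)|f_\lambda|$ for $\lambda_0<\lambda<\lambda_0+1$. Letting $\lambda\to\lambda_0$, we see that \eqref{hardy} fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inj}]
If $p>p_{\nu,\ell}$, then $f_{\lambda_0}$ is a solution. Assume now that $p\le p_{\nu,\ell}$, and that $F\in A^p_\nu$ is a non-zero solution. Its spectrum is a non-empty subset of $Z_\ell$. Let $\xi_0$ be a point of the spectrum of maximal rank $b\le\ell$. After composing $F$ with an element of $G$, we may assume that $\xi_0=\be_b$.

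We apply Lemma \ref{part} with $j=r$, and with $\chi=1$ near $\xi_0$. Let $\cO$ be a compact neighbourhood of the identity in $H$, so small that $\chi=1$ near $\cO\xi_0$. Then $F^g[\chi]\neq0$ for all $g\in\cO$. The spectrum of $F^g$ lies in $Z_b$. Writing $h_v=h_{r,v,\sigma}$, we therefore have
\[
F^g[\chi]=\sum_{v\in\Lambda_\sigma}\chi_v(D)\,F^g[\tilde\chi\circ h_v].
\]
The sum has $O(\sigma^{-ab})$ terms. By the second inequality in \eqref{young}, and by \eqref{haar},
\[
\int_\cO\|F^g[\chi]\|_\infty^p\,d\mu(g)\le C\sigma^{-abp+\frac{2n}r+\gamma_r}\max_v\int_{h_v\cO}\|F_{g^*\be}\|_p^p\,d\mu(g).
\]
The exponent of $\sigma$ is non-negative, because $\frac{2n}r+\gamma_r=2\nu+2+2a(r-1)$. The function $g\mapsto\|F_{g^*\be}\|_p^p$ is $\mu$-integrable, and $\Det g\to\infty$ uniformly on the sets $h_v\cO$ as $\sigma\to0$. So the right hand side tends to $0$, which is a contradiction.
\end{proof}

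\subsection{Seminorms and their supports}

We shall apply decoupling to two different norms, and it is convenient to isolate the properties they share.

\begin{definition}\label{type}
A seminorm $N$ on $C_c^\infty(V)$ is \emph{of type $p$} if, for some constant $C$:
\begin{itemize}
\item[(i)] $N(\chi)=0$ whenever $\supp\chi\cap\Ob=\emptyset$;
\item[(ii)] $N(m\chi)\le C\|m\|_\cM N(\chi)$ for all $m,\chi\in C_c^\infty(V)$;
\item[(iii)] if finitely many open sets $O_v$ are such that $\|\sum u_v\|_p^p\le\Gamma\sum\|u_v\|_p^p$ for all $u_v\in L^p(V)$ with spectrum in $O_v$, then $N(\sum\chi_v)^p\le C\,\Gamma\sum N(\chi_v)^p$ for all $\chi_v\in C_c^\infty(O_v)$.
\end{itemize}
We say that $N$ \emph{decays at rate $\gamma$ in row $j$} if, for each $\chi$, one has $N(\chi\circ h_{j,v,\sigma})^p=O(\sigma^\gamma)$ as $\sigma\to0$, uniformly for $v$ in bounded subsets of $W_j$.
\end{definition}

The \emph{support} of $N$ is the complement of the union of the open sets $O$ such that $N$ vanishes on $C_c^\infty(O)$. By a partition of unity, $N(\chi)$ depends only on the values of $\chi$ near $\supp N$.

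\begin{lemma}\label{key}
Let $N\neq0$ be a seminorm of type $p$. There is a point $\xi_0\in\supp N$ with the following property. If $\rank\pi_{j-1}\xi_0=\rank\pi_j\xi_0=b$, and $N$ decays at rate $\gamma$ in row $j$, then $\gamma\le\alpha(ab,p)$.
\end{lemma}

\begin{proof}
Choose $\xi_0\in\supp N$ which maximizes $\sum_s\rank\pi_s\xi$. Each of these ranks is lower semicontinuous. So they are all constant on $O\cap\supp N$, if $O$ is a small neighbourhood of $\xi_0$.

Let $j$, $b$, $\gamma$ be as in the statement, and put $d=ab$. Take $\chi\in C_c^\infty(O)$ with $N(\chi)>0$, and apply Lemma \ref{part}. By (a), $N(\chi)=N(\sum\chi_v)$. By (b), $N(\chi_v)^p\le CN(\tilde\chi\circ h_{j,v,\sigma})^p\le C\sigma^\gamma$. There are $O(\sigma^{-d})$ indices $v$. Hence Lemma \ref{dec} and (iii) give
\[
N(\chi)^p\le C_\varepsilon\,\sigma^{\gamma-\alpha(d,p)-\varepsilon}
\]
for arbitrarily small $\sigma$. Since $\varepsilon>0$ is arbitrary, $\gamma\le\alpha(d,p)$.
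\end{proof}

\subsection{Concentrating sequences and their powers}

We say that a sequence $\cF$ of functions of norm $1$ in $A^p_\nu$ \emph{concentrates on $Z_\ell$} if $N_F(\chi)\to0$ along $\cF$ whenever $\supp\chi\cap Z_\ell=\emptyset$. To such a sequence we attach the seminorm
\[
N_\cF(\chi)=\limsup_{F\in\cF}N_F(\chi).
\]
It is clearly of type $p$, with support in $Z_\ell$. It is non-zero by \eqref{tail} and \eqref{norm}. By \eqref{decay}, it decays at rate $\gamma_j$ in each row $j$.

\begin{lemma}\label{fail}
If \eqref{hardy} fails for a system of characteristic rank $\ell$, then some sequence in $A^p_\nu$ concentrates on $Z_\ell$.
\end{lemma}

\begin{proof}
Let $\supp\chi\cap Z_\ell=\emptyset$. After changing $\chi$ away from $\Ob$, we may assume that $\Sigma=\sum_{P\in\mathcal B}|P|^2$ is positive on its support. Then
\[
F^g[\chi]=\sum_{P\in\mathcal B}\bigl(\chi e^{\tr}\,\overline P/\Sigma\bigr)(D)\,\bigl(P(D)F^g\bigr)_\be .
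\]
Since $P(D)F^g=(P(gD)F)^g$, we get $N_F(\chi)\le C_\chi\|\,|\nabla_\cP F|\,\|_{L^p_\nu}$. So we may take any sequence of unit vectors along which the last norm tends to $0$.
\end{proof}

\begin{proposition}\label{lin}
Let $0\le\ell\le r-1$. If $\alpha(a\ell,p)<\gamma_r$, then no sequence in $A^p_\nu$ concentrates on $Z_\ell$.
\end{proposition}

\begin{proof}
Suppose that $\cF$ does, and let $\xi_0\in Z_\ell$ be given by Lemma \ref{key} for $N_\cF$. Since $\rank\xi_0<r$, there is a last index $j$ for which $\pi_{j-1}\xi_0$ and $\pi_j\xi_0$ have the same rank $b$. The ranks increase strictly after $j$, so $b+r-j\le\ell$. Therefore
\[
\gamma_j=\gamma_r-2a(r-j)\ge\gamma_r-2a(\ell-b).
\]
The function $b\mapsto\alpha(ab,p)+2a(\ell-b)$ is convex on $[0,\ell]$. It is smaller than $\gamma_r$ at $b=0$ because $\gamma_r>2a(r-1)$, and at $b=\ell$ by hypothesis. Thus $\alpha(ab,p)<\gamma_j$, which contradicts Lemma \ref{key}.
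\end{proof}

Proposition \ref{lin} falls short of $p_{\nu,\ell}$ by $(r-1-\ell)/\ell$. The next lemma removes the integer part of this loss.

\begin{lemma}\label{power}
Let $J\le p$ be a positive integer with $J\ell\le r-1$. If a sequence $\cF$ in $A^p_\nu$ concentrates on $Z_\ell$, then the sequence of the powers $F^J$, $F\in\cF$, concentrates on $Z_{J\ell}$ in $A^{p/J}_\nu$.
\end{lemma}

\begin{proof}
The powers have norm $1$. With the normalization corresponding to the exponent $p/J$, we have $(F^J)^g=(F^g)^J$. So, writing $f=(F^g)_\be$,
\[
(F^J)^g[\chi]=(\chi e^{\tr})(D)\,(f^J).
\]
Suppose that $\supp\chi\cap Z_{J\ell}=\emptyset$, and choose $T>0$ with $\tr<T$ on $\supp\chi$. Take $\psi\in C_c^\infty(V)$ equal to $1$ near $\Ob\cap\{\tr\le T\}$. Write $\psi=\psi_1+\psi_2$, where $\supp\psi_2$ misses $Z_\ell$ and $\supp\psi_1$ lies in a small neighbourhood of $Z_\ell\cap\supp\psi$. Since the rank is subadditive, we can arrange that no sum of $J$ points of $\supp\psi_1$ belongs to $\supp\chi$.

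Decompose $f=f_1+f_2+f_3$, with $f_1=\psi_1(D)f$ and $f_2=\psi_2(D)f$, and expand $f^J$. The multiplier $\chi e^{\tr}$ annihilates $f_1^J$. It also annihilates every product containing $f_3$, since such a product has spectrum in $\{\tr\ge T\}$. Each remaining product contains $f_2$. H\"older's inequality on $H\times V$ now gives
\[
N_{F^J}(\chi)\le C\,N_F(\psi_2e^{-\tr})\,\|F\|_{L^p_\nu}^{J-1},
\]
which tends to $0$ along $\cF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 2]
By Lemma \ref{fail}, it suffices to exclude concentrating sequences. For $\ell=0$, Proposition \ref{lin} does so. Let $\ell\ge1$ and $J=\lfloor(r-1)/\ell\rfloor$. If $p<J$, then $\alpha(a\ell,p)\le a\ell p<\gamma_r$, and the same proposition applies.

Let $p\ge J$. The hypothesis on $p$ reads $a\ell p-aJ\ell-2<\gamma_r$. We also have $aJ\ell<\gamma_r$ and, since $\nu\ge1$,
\[
a\ell p/2<\nu+1+a(r-1)\le\gamma_r .
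\]
These three inequalities say that $\alpha(aJ\ell,p/J)<\gamma_r$. We conclude by Lemma \ref{power} and Proposition \ref{lin}.
\end{proof}

\section{Products on a larger cone}

Part 3 of Theorem \ref{main} will follow from the next statement.

\begin{proposition}\label{bil}
Let $\ell\le r-2$, and suppose that $k:=2\ell-(r-1)\ge1$. Assume \eqref{large} and $2\le p<p_{\nu,\ell}$. Then no sequence in $A^p_\nu$ concentrates on $Z_\ell$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, part 3]
Write $r-1+k=2J\ell$, so that $J$ is the least integer with $2J\ell>r-1$. We have $J\ell\le r-2$. This is clear if $J=1$, and if $J\geq2$ then $J\ell\le2(J-1)\ell<r-1$. In particular $k\le r-3$.

Let $p<p_{\nu,\ell}$. If $p<2J$, then $\alpha(a\ell,p)\le a\ell p<2a(r-1)<\gamma_r$, and Proposition \ref{lin} excludes concentrating sequences. Otherwise $2\le p/J<p_{\nu,J\ell}$, and they are excluded by Lemma \ref{power} and Proposition \ref{bil}. In both cases Lemma \ref{fail} gives \eqref{hardy}.
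\end{proof}

The rest of this section is the proof of Proposition \ref{bil}. Its hypotheses force $k<\ell$ and $r\ge4$. By the classification of symmetric cones, $V$ is then the algebra of Hermitian $r\times r$ matrices over $\R$, $\mathbb C$ or $\mathbb H$. Suppose that $\cF$ concentrates on $Z_\ell$. Put
\[
q=p/2,\qquad E=2\nu-a(r-1+3k).
\]
Condition \eqref{large} says that $E\ge-1$, and the condition $p<p_{\nu,\ell}$ says that $a\ell(p-6)<E+2$. Consequently
\begin{equation}\label{arith}
ab(q-3)<E+2\qquad\text{for }0\le b\le2\ell .
\end{equation}

\subsection{Localization of the first rows}

Let $\xi_0$ be given by Lemma \ref{key} for $N_\cF$. We claim that $\pi_{k+1}\xi_0$ has rank $k+1$. Otherwise there is $b\le k$ such that $\pi_b\xi_0$ and $\pi_{b+1}\xi_0$ both have rank $b$, and then $\gamma_{b+1}\le\alpha(ab,p)$. This is false for $b=0$. For $1\le b\le k$ we have $\gamma_{b+1}=E+3ak+2ab\ge E+5ab$. On the other hand $ab<E+5ab$, and \eqref{arith}, used for $b$ and for $2b$, gives
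\[
abp/2<E+2+3ab\le E+5ab,\qquad ab(p-1)-2<E+5ab .
\]
This proves the claim.

Fix a smooth function $\varphi$, compactly supported in the open cone of $V(\be_{k+1},1)$ and equal to $1$ near $\pi_{k+1}\xi_0$. For $F\in\cF$ and $g\in H$, define the holomorphic function
\[
\Phi^g=(\varphi\circ\pi_{k+1})(D)\,F^g,
\]
where the multiplier acts in the real variable. Choose $\chi_0$ with $N_\cF(\chi_0)>0$, supported so close to $\xi_0$ that $\Phi^g[\chi_0]=F^g[\chi_0]$. After passing to a subsequence, we may assume that $N_F(\chi_0)\ge c>0$ for all $F\in\cF$.

If $j\ge k+2$ and $h=h_{j,v,\sigma}$, then $\pi_{k+1}h=\pi_{k+1}$. Hence
\begin{equation}\label{equiv}
\Phi^{hg}(z)=(\Det h)^{1/p}\,\Phi^g(h^*z).
\end{equation}

\subsection{An auxiliary norm}

Let $V^0\subset V$ be the space of matrices whose lower right block of size $r-k$ vanishes. On any Euclidean space we write $\omega(s)=(1+|s|^2)^{-n}$. For $R\ge1$ and $f_1,f_2\in L^p(H\times V)$, define
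\[
B_R(f_1,f_2)=\int_H\int_V\int_{V^0}|f_1(g,x)|^q\,|f_2(g,x+s)|^q\,\omega(s/R)\,ds\,dx\,d\mu(g),
\]
and $Q_R(f)=B_R(f,f)$. The function $\omega$ is positive, integrable and positive definite. So $Q_R(f)^{1/2}$ is a Hilbertian seminorm of $|f|^q$, which is translation invariant and increases with $|f|$. It follows that
\begin{gather}
B_R(f_1,f_2)\le Q_R(f_1)^{1/2}Q_R(f_2)^{1/2}\le C_R\|f_1\|_p^q\,\|f_2\|_p^q,\label{CS}\\
Q_R(m(D)f)\le\|m\|_\cM^p\,Q_R(f).\label{mult}
\end{gather}
For the last inequality we use $|m(D)f|^q\le\|m\|_\cM^{q-1}\,|\check m|*|f|^q$.

For $y\in\Omega$, let $I_R(y)$ be the value of $Q_R$ at the function $(g,x)\mapsto\Phi^g(x+iy)$.

\begin{lemma}\label{IR}
The following estimates hold, with constants independent of $R\ge1$ and $F\in\cF$.
\begin{itemize}
\item[(a)] $I_R(h_{j,v,\sigma}^*\,y)\le C\sigma^{\gamma_j-ak}I_R(y)$ for $j\ge k+2$, $0<\sigma\le2$ and bounded $v$.
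\item[(b)] $I_R(\be/2)\le CI_R(\be)$.
\item[(c)] $I_R(\be)\ge c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $h=h_{j,v,\sigma}$. The map $h^*$ preserves $V^0$. Its determinant on $V^0$ is $\sigma^{-ak}$, since row $j$ of a matrix in $V^0$ has $k$ free entries. Also $h^{-1}$ is bounded, so $\omega(h^*s/R)\le C\omega(s/R)$. We replace $(x,s)$ by $(h^*x,h^*s)$ in the integral, and use \eqref{equiv} and \eqref{haar}. The powers of $\Det h$ cancel, and (a) follows.

(b) Apply (a) with $v=0$ and $\sigma=\sqrt2$ in each row $j\geq k+2$. This gives $I_R(y_1)\le CI_R(\be)$ for $y_1=(\be+\be_{k+1})/2$. Next, $(\Phi^g)_{\be/2}=m(D)(\Phi^g)_{y_1}$, where $m=(\varphi_1e^{\tr/2})\circ\pi_{k+1}$ and $\varphi_1$ is a test function equal to $1$ near $\supp\varphi$. We conclude by \eqref{mult}.

(c) The function $f=\Phi^g[\chi_0]$ has its spectrum in a fixed compact set. So it is reproduced by convolution along $V^0$ with a fixed Schwartz function, and
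\[
|f(g,x)|^q\le C\int_{V^0}|f(g,x+s)|^q\,\omega(s)\,ds .
\]
Together with \eqref{mult}, this gives $N_F(\chi_0)^p\le CQ_1(f)\le CQ_R(f)\le C'I_R(\be)$.
\end{proof}

\subsection{A seminorm of type $p/2$}

Let $\tilde V$ be the algebra of Hermitian matrices of size $r+k=2\ell+1$ over the same field. It has the same Peirce constant $a$. We use the notions of Sections 2 and 3 in $\tilde V$, marking them with a tilde when needed.

Divide the indices into three consecutive blocks, of sizes $k$, $k$ and $r-k$. For $X\in\tilde V$, let $X'\in V$ be obtained by deleting the second block of rows and columns, and $X''\in V$ by deleting the first. Let $X_{12}$ be the $k\times k$ block in position $(1,2)$. Then $X'\in V$, $X''-X'\in V^0$ and $X_{12}$ are linear coordinates on $\tilde V$. We extend $X\mapsto X'$ and $X\mapsto X''$ to the complexifications, and define on the tube over $\tilde\Omega$
\[
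\Psi^g(Z)=\Phi^g(Z')\,\Phi^g(Z'').
\]
Consider the weight and the norm
\[
\varpi_R(X)=R^{-ak^2}\omega\Bigl(\frac{X''-X'}R\Bigr)\omega\Bigl(\frac{X_{12}}R\Bigr),\qquad
\|u\|_{(R)}^q=\int_H\int_{\tilde V}|u(g,X)|^q\varpi_R(X)\,dX\,d\mu(g).
\]
Integrating in $X_{12}$, we find a constant $c_0>0$ such that
\begin{equation}\label{prod}
\|f_1(g,X')f_2(g,X'')\|_{(R)}^q=c_0\,B_R(f_1,f_2).
\end{equation}
Also $\varpi_R(X+Y)\le(1+C|Y|/R)^{4n}\varpi_R(X)$. Hence, for $m\in\mathcal S(\tilde V)$,
\begin{equation}\label{wmult}
\|m(D)u\|_{(R)}\le\|u\|_{(R)}\int_{\tilde V}|\check m(Y)|\,(1+C|Y|/R)^{4n}\,dY .
\end{equation}
The last integral tends to $\|m\|_\cM$ as $R\to\infty$. For $\chi\in C_c^\infty(\tilde V)$ we define
\[
\tilde N(\chi)=\limsup_{R\to\infty}\ \limsup_{F\in\cF}\ \frac{\|\Psi^g[\chi]\|_{(R)}}{I_R(\be)^{1/q}} .
\]

\begin{lemma}\label{big}
$\tilde N$ is a non-zero seminorm of type $q$. At every point $\Xi$ of its support, $\rank\Xi\le2\ell$ and $\rank\tilde\pi_{2k+1}\Xi=2k+1$. For $2k+1\le b\le2\ell$, it decays at rate $E+2ab$ in row $b+1$.
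\end{lemma}

\begin{proof}
\emph{Type.} By \eqref{prod}, $\|(\Psi^g)_{\lambda\tilde\be}\|_{(R)}^q=c_0I_R(\lambda\be)$. So \eqref{wmult} shows that $\tilde N$ is finite and satisfies (ii) of Definition \ref{type}. Property (i) is clear. The seminorm is non-zero, because \eqref{tail}, \eqref{wmult} and Lemma \ref{IR}(b) give $\tilde N(\theta_\lambda)\to c_0^{1/q}$ as $\lambda\to\infty$.

To prove (iii), let $\vartheta$ be the convolution of $\varpi_1^{1/q}$ with a non-negative, non-zero Schwartz function with compact spectrum. Then $\vartheta$ has compact spectrum, and $R^{-ak^2}\vartheta(X/R)^q$ is comparable to $\varpi_R(X)$, uniformly in $R$. Let $\chi_v\in C_c^\infty(O_v)$. For all large $R$, the functions $\vartheta(\cdot/R)\Psi^g[\chi_v]$ have spectrum in $O_v$. We apply to them the assumed inequality in $L^q(\tilde V)$, integrate in $g$, and pass to the limits.

\emph{Support.} Let $\iota',\iota'':V\to\tilde V$ be the adjoints of $X\mapsto X'$ and $X\mapsto X''$; they complete a matrix by zeros. The spectrum of $\Psi^g$ lies in the closed set of the sums $\iota'\xi_1+\iota''\xi_2$, where $\xi_1,\xi_2\in\Ob$ and $\pi_{k+1}\xi_1,\pi_{k+1}\xi_2\in\supp\varphi$. The leading block of size $2k+1$ of such a sum is positive definite. Indeed, a null vector of this block is a null vector of the corresponding blocks of both summands. The first summand forces its coordinates $1,\dots,k$ and $2k+1$ to vanish, and the second forces the others to vanish.

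Next, suppose that $\supp\chi$ misses $\tilde Z_{2\ell}$, which contains $\iota'Z_\ell+\iota''Z_\ell$. Decompose $f=(\Phi^g)_\be$ as $f_1+f_2+f_3$, as in the proof of Lemma \ref{power}, choosing $\psi_1$ so that $\iota'\supp\psi_1+\iota''\supp\psi_1$ misses $\supp\chi$. In
\[
\Psi^g[\chi]=(\chi e^{\tr})(D)\bigl[f(X')f(X'')\bigr]
\]
only products containing $f_2$ survive. By \eqref{wmult}, \eqref{prod} and \eqref{CS},
\[
\|\Psi^g[\chi]\|_{(R)}\le C_R\,N_F(\psi_2e^{-\tr}).
\]
For fixed $R$ this tends to $0$ along $\cF$. Lemma \ref{IR}(c) then gives $\tilde N(\chi)=0$.

\emph{Decay.} Let $\tilde h=\tilde h_{b+1,v,\sigma}$ and $Y=\tilde h^*\tilde\be$. We identify $v$ with a row vector of length $b$. Then
\[
Y=\tilde\be-\tilde c_{b+1}+\sigma^{-2}u^*u,\qquad u=(-v,1,0,\dots,0).
\]
Put $j=b+1-k\ge k+2$. The submatrices $Y'$ and $Y''$ have the same form as $Y$. Namely, $Y'=h_{j,v',\sigma}^*\be$ and $Y''=h_{j,v'',\sigma}^*\be$, where $v'$ and $v''$ are obtained from $v$ by deleting a block of entries. By \eqref{prod}, \eqref{CS} and Lemma \ref{IR}(a),
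\[
\|(\Psi^g)_Y\|_{(R)}^q\le c_0\,I_R(Y')^{1/2}I_R(Y'')^{1/2}\le C\sigma^{\gamma_j-ak}I_R(\be).
\]
Now \eqref{cut} and \eqref{wmult} give $\tilde N(\chi\circ\tilde h)^q\le C\|\chi e^{\tr}\|_\cM^q\,\sigma^{\gamma_j-ak}$. Finally, $\gamma_j-ak=E+2ab$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{bil}]
Let $\Xi_0$ be given by Lemma \ref{key} for $\tilde N$. This matrix is singular, while its leading block of size $2k+1$ is not. So there is $b$, with $2k+1\le b\le2\ell$, such that $\tilde\pi_b\Xi_0$ and $\tilde\pi_{b+1}\Xi_0$ both have rank $b$. Lemmas \ref{key} and \ref{big} give
\[
E+2ab\le\alpha(ab,q).
\]
However, $E\ge-1$ and $ab\ge3$. So $ab<E+2ab$, and \eqref{arith} gives
\[
ab(q-1)-2<E+2ab,\qquad \frac{abq}2<\frac{E+2+3ab}2\le E+2ab .
\]
Thus $\alpha(ab,q)<E+2ab$, a contradiction.
\end{proof}

\section{Open questions}

\noindent(I) \emph{Does part 3 of Theorem \ref{main} hold without \eqref{large}?}

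\smallskip
We expect that it does. The values of $p$ left undecided form an interval of length less than $1$, immediately below $p_{\nu,\ell}$. They occur only when $\ell$ does not divide $r-1$ and $\nu<\frac nr+\frac32(ak-1)$. The first instance is the system of minors of order three on real symmetric $4\times4$ matrices, with $\frac32<\nu<\frac52$ and $\nu+\frac72\le p<\nu+4$.

\bigskip
\noindent(II) \emph{What is the range of \eqref{hardy} in the mixed norm spaces $L^{p,q}_\nu$ of \cite{BBGR}?}

\smallskip
Powers behave well in these spaces. Our use of decoupling, on the other hand, relies on having the same exponent in $x$ and in $g$.

\end{document}
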